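\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}
\theoremstyle{plain}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\gf}{\mathfrak g}
\newcommand{\af}{\mathfrak a}
\newcommand{\lf}{\mathfrak l}
\newcommand{\uf}{\mathfrak u}
\newcommand{\ssf}{\mathfrak s}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Rc}{\mathcal R}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
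\DeclareMathOperator{\disp}{disp}

\title{The critical growth rate in strong property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lafforgue's strong property (T) provides a projection onto the
invariant vectors in representations of sufficiently slow exponential
growth. We determine how slow the growth must be for several families
of simple Lie groups.

For $\SU(m,n)$ with $2\le m\le n$, and for $\SO_0(m,n)$ with
$2\le m\le n-4$, we give a necessary and sufficient condition on an
arbitrary weight. For Hilbert space representations bounded by
$C\|g\|^s$ it reads $s<m-1$. For $\theta$-Hilbertian spaces it reads
$s<\theta(m-1)$. We also compute the critical exponent for the complex
groups of types $D$ and $E$, for $\SO^*(2n)$ with $n\ge5$, and for the
two exceptional Hermitian groups. The same thresholds govern fixed
points of affine actions of these groups and of their cocompact
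lattices. The positive results follow from one criterion, valid for
every simple Lie group with finite center.
\end{abstract}

\maketitle

\section{Introduction}

Kazhdan's property (T) says that the invariant vectors of a unitary
representation can be found by averaging, with a speed of convergence
that does not depend on the representation. Lafforgue \cite{L}
discovered that for $\SL(3,\R)$ this survives when the operators are
allowed to grow at a small exponential rate. His strong property (T)
was extended to all simple Lie groups of higher rank by de Laat and
de la Salle \cite{LS}, and to their lattices by de la Salle \cite{S1}.
It is an ingredient in the work of Brown, Fisher and Hurtado on
Zimmer's conjecture \cite{BFH}.

How much growth can be allowed? The arguments of \cite{L,LS,LMS} give
explicit sufficient rates, but no examples that match them. We know of
no published determination of the optimal rate for a simple group of
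higher rank. That is the problem addressed here.

\subsection{Growth classes}

Let $G$ be a connected noncompact simple Lie group with finite center.
Fix a maximal compact subgroup $K$ and a Cartan subspace $\af$, and
write $\kappa:G\to\overline{\af^+}$ for the Cartan projection.
A \emph{weight} is a locally bounded submultiplicative function
$w:G\to[1,\infty)$. Its \emph{growth rate} is
\[
 \gamma_w(H)=\lim_{t\to\infty}t^{-1}\log w(\exp tH)\qquad(H\in\af).
\]
This function is convex, positively homogeneous and invariant under the
Weyl group. By submultiplicativity,
\begin{equation}\label{eq:fekete}
 w(g)\ge c\,e^{\gamma_w(\kappa(g))}
\end{equation}
for some $c>0$. Representations are strongly continuous. We say that
$\pi$ has \emph{growth $w$} if $\|\pi(g)\|\le Cw(g)$ for some $C$.
We write $\gamma_\pi(H)$ for the logarithm of the spectral radius of
$\pi(\exp H)$.

For $0<\theta\le1$ let $\Ec_\theta$ be the class of complex Banach
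spaces $E$ such that
\begin{equation}\label{eq:class}
 \|R\otimes1_E\|_{L^2(E)\to L^2(E)}\le\|R\|_{L^2\to L^2}^{\theta}
\end{equation}
whenever $R$ is a contraction on both $L^1$ and $L^\infty$ of a measure
space; see \cite{P}. It suffices to test finite measure spaces. Hence
$\Ec_\theta$ is stable under subspaces, quotients, duals, ultraproducts
and $L^2$-sums. It contains the $\theta$-Hilbertian spaces, that is,
the complex interpolation spaces $(E_0,E_1)_\theta$ with $E_1$ a
Hilbert space. In particular it contains $L^p$ for
$\theta=2/\max(p,p')$. The class $\Ec_1$ consists of the Hilbert spaces.

We study the following two properties.
\begin{itemize}
\item[$\mathrm T(w,\theta)$:] For every $C\ge1$ there are
$f_j\in C_c(G)$ such that $\pi(f_j)$ converges in norm to a projection
onto $E^G$, uniformly over all representations $(\pi,E)$ with
$E\in\Ec_\theta$ and $\|\pi(g)\|\le Cw(g)$.
\item[$\mathrm F(w,\theta)$:] Every continuous affine action on a space
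in $\Ec_\theta$ whose linear part has growth $w$ has a fixed point.
\end{itemize}
Strong property (T), as formulated in \cite{S1}, asserts that for every
weight $w$ one has $\mathrm T(w^s,1)$ for some $s>0$.

\subsection{Unitary and orthogonal groups}

For these groups the answer depends only on the growth along a single
one-parameter subgroup.

\begin{introtheorem}\label{thm:A}
Let $G=\SU(m,n)$ with $2\le m\le n$, or $G=\SO_0(m,n)$ with
$2\le m\le n-4$. Let $H_{m-1}\in\af$ have the eigenvalues $1$ and $-1$,
each with multiplicity $m-1$, and no other nonzero eigenvalue.
For every weight $w$ and every $0<\theta\le1$,
\[
 \mathrm T(w,\theta)\iff\mathrm F(w,\theta)\iff
 \gamma_w(H_{m-1})<\theta(m-1).
\]
\end{introtheorem}

For powers of the operator norm the critical exponent is thus
$\theta(m-1)$, independently of $n$.

\subsection{A criterion for all simple groups}

Let $\alpha$ be a simple restricted root. Put $\alpha'=2\alpha$ if this
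is a root, and $\alpha'=\alpha$ otherwise. Let $\uf$ be the sum of the
positive root spaces other than $\gf^\alpha$ and $\gf^{2\alpha}$.
For $0\ne X\in\gf^{\alpha'}$ define
\begin{equation}\label{eq:d}
 d_\alpha(H)=\tfrac12\tr\bigl(\ad H\,\big|\,[X,\uf]\bigr)
 \qquad(H\in\ker\alpha),
\end{equation}
with the trace taken over $\R$. This does not depend on $X$, because
$Z_K(\af)$ is transitive on the lines in $\gf^{\alpha'}$.

\begin{introtheorem}\label{thm:B}
Suppose that for each simple root $\alpha$ there is an
$H\in\overline{\af^+}$ with
\[
 \alpha(H)=0\qquad\text{and}\qquad\gamma_w(H)<\theta\,d_\alpha(H).
\]
Then $G$ has $\mathrm T(w,\theta)$ and $\mathrm F(w,\theta)$.
\end{introtheorem}

The criterion is also sharp for further groups, among them five
exceptional ones. For a Hermitian group of real rank $m$ we write the
long positive roots as $2e_1,\dots,2e_m$ and put
$\Lambda(g)=\exp\bigl((e_1+\dots+e_m)(\kappa(g))\bigr)$.

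\begin{introtheorem}\label{thm:C}
For the groups and weights below and for $s\ge0$, each of
$\mathrm T(w^s,\theta)$ and $\mathrm F(w^s,\theta)$ holds if and only
if $s<\theta s_G$.
\[
\begin{array}{c|cccc}
 G&\SO(2n,\C),\ n\ge4&E_6(\C)&E_7(\C)&E_8(\C)\\ \hline
 s_G\text{ for }w=\|\Ad(\cdot)\|&n-2&4&6&10
\end{array}
\]
\[
\begin{array}{c|ccc}
 G&\SO^*(2n),\ n\ge5&E_{6(-14)}&E_{7(-25)}\\ \hline
 s_G\text{ for }w=\Lambda&2&3&4
\end{array}
\]
\end{introtheorem}

The fixed point statements hold with the same thresholds for every
cocompact lattice (Proposition~\ref{prop:lattice}). For groups not
listed in Theorems~\ref{thm:A} and~\ref{thm:C}, such as the symplectic
groups, we prove only the sufficient condition of Theorem~\ref{thm:B}.
Nonuniform lattices are not treated.

\subsection{The method and earlier work}

If strong property (T) fails, then some space of nonconstant functions
on the flag manifold carries a norm of the prescribed growth. We
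construct one measure on $G$ and let it act on that space. For the
supremum norm near a rank one fiber, the measure is almost a nonzero
idempotent. For the given norm it is a strict contraction. These facts
are incompatible. The measure lives at very high frequency, so the
growth of the representation enters through a single group element.
This is why no loss occurs in the exponent.

Several ingredients have precedents. Decay estimates based on
Heisenberg subgroups go back to Howe and Cowling; see \cite{Oh}.
Averages over root subgroups were used for Banach property (T) by
Oppenheim \cite{Op}. Our idempotent is an archimedean version of the one
in Jacquet's lemma for $p$-adic groups. Norms of prescribed growth are
compared in \cite[\S5.3]{BGKKS} by combining Bernstein's inequality
with a contraction of the open cell, as we do in
Lemma~\ref{lem:idempotent}. We also use transference \cite{CW} and the
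limits of normalized coboundaries of \cite{Sh,S2}.

\subsection{Structure of the paper}

Section~\ref{sec:harmonic} reduces Theorem~\ref{thm:B} to a statement
about harmonic vectors, which is proved in Section~\ref{sec:key}.
Section~\ref{sec:examples} constructs actions without fixed points.
In Section~\ref{sec:rates} we check that the two bounds agree.

\section{Harmonic vectors and Kazhdan projections}\label{sec:harmonic}

Let $\Ac_0$ be the commutative convolution algebra spanned by
$C_c^\infty(K\backslash G/K)$ and the Haar probability measure of $K$.
Put $\chi_0(f)=\int f$ and $I=\ker\chi_0$. A $K$-fixed vector $v$ is
\emph{harmonic} if $\pi(I)v=0$.

\begin{theorem}\label{thm:harmonic}
Let $(\pi,E)$ be a representation with $E\in\Ec_\theta$. Suppose that
the hypothesis of Theorem~\ref{thm:B} holds with $\gamma_\pi$ in place
of $\gamma_w$. Then every harmonic vector in $E$ is $G$-invariant.
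\end{theorem}

\subsection{Deduction of Theorem~\ref{thm:B}}

A cocycle $b$ for $\pi$ defines a representation on $E\oplus\C$ by
\[
 \pi_b(g)(v,c)=(\pi(g)v+cb(g),c).
\]
It is triangular, so $\gamma_\pi\le\gamma_w$ implies
$\gamma_{\pi_b}\le\gamma_w$.

Fix $C\ge1$, and let $\Rc$ be the class of representations occurring in
$\mathrm T(w,\theta)$. Fix a compact neighborhood $Q$ of the identity
and put $\disp(v)=\sup_{g\in Q}\|\pi(g)v-v\|$.

\begin{lemma}\label{lem:disp}
There are a finite set $I_0\subset I$ and an $\epsilon>0$ such that
\[
 \max_{f\in I_0}\disp(\pi(f)v)\ge\epsilon\disp(v)
 \qquad\bigl((\pi,E)\in\Rc,\ v\in E^K\bigr).
\]
\end{lemma}

\begin{proof}
Otherwise there is a net $(\pi_j,v_j)$ with $\disp(v_j)=1$ and
$\disp(\pi_j(f)v_j)\to0$ for all $f\in I$. Replace $v_j$ by
$\pi_j(f_0)v_j$, where $f_0\in\Ac_0$ is smooth of integral one. The
displacement still tends to one. The cocycles $\pi_j(g)v_j-v_j$ are now
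bounded and equicontinuous on compact sets. Their ultralimit $b$ is a
nonzero continuous cocycle vanishing on $K$. The closed span $E$ of
$b(G)$ carries a representation in $\Rc$.

For $f\in I$ the vector $\int fb$ is the ultralimit of $\pi_j(f)v_j$,
so it is invariant. Hence $(0,1)$ is harmonic in $(E/E^G)\oplus\C$.
By Theorem~\ref{thm:harmonic} it is invariant. Thus $b$ takes values in
$E^G$ and is a homomorphism from $G$ to an abelian group. This forces
$b=0$, a contradiction.
\end{proof}

Let $\Ac$ be the Banach algebra obtained from $\Ac_0$ with the seminorm
$\sup_{\pi\in\Rc}\|\pi(f)\|$.

\begin{lemma}\label{lem:isolated}
The character $\chi_0$ is isolated in the spectrum of $\Ac$.
\end{lemma}

\begin{proof}
Let $\chi$ be a character of $\Ac$. The functionals
$f\mapsto\langle\pi(f)v,\eta\rangle$ with $\pi\in\Rc$ and
$\|v\|,\|\eta\|\le1$ norm $\Ac$. They form an absolutely convex set,
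since $\Rc$ is stable under $\ell^2$-sums. By the bipolar theorem,
$\chi$ is a pointwise limit of such functionals.

Apply to the vectors a smooth $f_1\in\Ac_0$ with $\chi(f_1)=1$, pass to
an ultraproduct, and restrict to the closed span of the orbit. We obtain
$(\pi,E)\in\Rc$ and $K$-fixed $v\in E$, $\eta\in E^*$ with
$\langle\pi(f)v,\eta\rangle=\chi(f)$. Let
\[
 E_0=\{u\in E:\langle\pi(g)u,\eta\rangle=0\text{ for all }g\in G\}.
\]
The coefficient of $\pi(f)v-\chi(f)v$ against $\eta$ is
bi-$K$-invariant and is annihilated by $\Ac_0$, so it vanishes.
The image of $v$ in $E/E_0$ is therefore a nonzero eigenvector with
eigenvalue $\chi$. If $\chi\ne\chi_0$ it is not invariant, and
Lemma~\ref{lem:disp} gives $\max_{f\in I_0}|\chi(f)|\ge\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Shilov's theorem gives an idempotent $p\in\Ac$ whose Gelfand transform
is the indicator function of $\chi_0$. The finitely many elements $fp$,
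$f\in I_0$, commute and are quasinilpotent. For $v\in\pi(p)E$, iteration
of Lemma~\ref{lem:disp} gives
\[
 \epsilon^k\disp(v)\le C'\|v\|
 \max_{f_1,\dots,f_k\in I_0}\|f_1\cdots f_kp\|.
\]
The $k$-th root of the maximum tends to zero. Hence $v$ is invariant,
and $\pi(p)$ is a projection onto $E^G$. In particular $p=f_0p$, so $p$
is a limit of smooth functions. This proves $\mathrm T(w,\theta)$.

Given a cocycle $b$, apply this conclusion to the weight
$\|\pi_b(\cdot)\|$. The projection preserves the last coordinate,
because $\chi_0(p)=1$. It therefore sends $(0,1)$ to a fixed point of
the affine action.
\end{proof}

\subsection{Cocompact lattices}

\begin{prop}\label{prop:lattice}
A cocompact lattice $\Gamma<G$ has $\mathrm F(w|_\Gamma,\theta)$ if and
only if $G$ has $\mathrm F(w,\theta)$.
\end{prop}

\begin{proof}
If $x$ is $\Gamma$-fixed in an affine $G$-action, then
$\int_{G/\Gamma}gx\,dg$ is $G$-fixed. Conversely, let $\Gamma$ act
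affinely on $E$. Then $G$ acts on the locally square-integrable
$\Gamma$-equivariant maps $G\to E$. Use the $L^2$-norm on a relatively
compact fundamental domain. The return cocycle of $g$ lies in $Q_1gQ_1$
for a fixed compact set $Q_1$, so the linear part has growth $w$. A fixed
map is almost everywhere constant, and its value is fixed by $\Gamma$.
\end{proof}

\subsection{Boundary values}

Let $P=MAN$ be a minimal parabolic subgroup, and put $\Fc=G/P$.
We use the following theorem of Oshima and Sekiguchi; see
\cite[Theorem~12.2]{BS}. Let $\lambda\in\af^*$ be dominant, and consider
distributions on $G$ with $F(gman)=a^{\lambda-\rho}F(g)$. The Poisson
transform
\[
 F\longmapsto\int_KF(\,\cdot\,k)\,dk
\]
is a topological isomorphism onto the space of joint eigenfunctions on
$G/K$ with parameter $\lambda$ and at most exponential growth.

Take $\lambda=\rho$, and let $v\in E$ be harmonic. We obtain a continuous
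map $\eta\mapsto F_\eta$ from $E^*$ to $\mathcal D'(\Fc)$, where $F_\eta$
has Poisson transform $\langle\pi(\cdot)v,\eta\rangle$. For a compactly
supported measure $T$ on $G$ put
\[
 T^\flat F(x)=\int F(gx)\,dT(g).
\]
Then
\begin{equation}\label{eq:equivariance}
 F_{\pi(T)^*\eta}=T^\flat F_\eta .
\end{equation}

\section{Invariance of harmonic vectors}\label{sec:key}

We now prove Theorem~\ref{thm:harmonic}. Suppose that $v$ is harmonic
and not invariant. Let $\mathcal Y$ be the space of those $F_\eta$ that
are smooth. It is stable under every $T^\flat$. Smoothing shows that it
contains a nonconstant function.

\subsection{A rank one fiber}

For a simple root $\alpha$ let $P_\alpha\supset P$ be the parabolic
subgroup with nilradical $\uf$ and Levi algebra
$\lf=\mathfrak z_\gf(\ker\alpha)$. These subgroups generate $G$. Hence we
can fix $\alpha$ so that some element of $\mathcal Y$ is nonconstant on
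$Z=P_\alpha/P$. Choose $H$ on the corresponding wall with
\begin{equation}\label{eq:gap}
 \gamma_\pi(H)<\theta d_\alpha(H).
\end{equation}
By continuity we may assume that all other simple roots are positive
on $H$.

Let $\ssf$ be the noncompact simple ideal of $\lf$. Let $S$ be its
analytic subgroup, and put $K_S=K\cap S$. The group $K_S$ is transitive
on $Z$, while $\exp\uf$ and $\exp\R H$ act trivially on $Z$. Write
$\bar\uf$ for the opposite nilradical. On the open cell
$\exp(\bar\uf)Z\simeq\bar\uf\times Z$ define the retraction
$r(\exp(Y)z)=z$. All Lie algebras carry the usual $K$-invariant inner
product.

\begin{lemma}[Frequency projections]\label{lem:frequency}
There are $J\in\operatorname{Lie}(K_S)$, a constant $C_0$, an unbounded
set of numbers $N\ge1$, and convolution idempotents $e_N\in C(K_S)$ with
the following properties.
\begin{enumerate}[(i)]
\item $\|e_N\|_1\le C_0$ and $e_N*\delta_{\exp sJ}=e^{iNs}e_N$.
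\item Every $\Phi\in e_N^\flat C(Z)$ has Lipschitz constant at most
$C_0N\|\Phi\|_\infty$.
\item $e_N^\flat(\mathcal Y|_Z)\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $S$ acts isometrically and nontrivially on $\mathcal Y|_Z$.
This space is therefore infinite dimensional and contains infinitely
many $K_S$-types. For an irreducible representation $\tau$ with highest
weight $\lambda$ and unit highest weight vector $u$, put
\[
 e(k)=\dim\tau\cdot\overline{\langle\tau(k)u,u\rangle}.
\]
This is an idempotent, and (iii) holds for infinitely many $\tau$.
Along a subsequence there is a fixed $J$ in the Lie algebra of the
maximal torus such that $d\tau(J)u=iNu$ with $N\asymp|\lambda|$. This
gives the identity in (i). Bernstein's inequality along one-parameter
subgroups of $K_S$ gives (ii).

To bound $\|e\|_1$ we may pass to the simply connected cover of the
derived group. Write $\lambda=2\mu+\varepsilon$, with $\mu$ dominant and
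$\varepsilon$ a sum of distinct fundamental weights. Highest weight
coefficients are multiplicative in the weight. Schur orthogonality
therefore gives $\|e\|_1\le\dim\tau_\lambda/\dim\tau_\mu$. By Weyl's
formula this is at most $2^l$, where $l$ is the number of positive roots
of $K_S$.
\end{proof}

\subsection{The test measure}

Fix a smooth radial probability density $\nu$ supported in the unit ball
of $\bar\uf$. For $0<\delta\le1$ choose smooth probability densities
$\psi$ on $\lf$ and $\mu$ on $\uf$, supported in the balls of radius
$\delta$. Let $\nu_N,\psi_N,\mu_N$ be their images under
\[
 Y\mapsto\exp(Y/\sqrt N),\qquad W\mapsto\exp(W/N),\qquad
 X\mapsto\exp(X/\sqrt N).
\]
With $a=\exp tH$, define
\[
 T=e_N*\nu_N*\psi_N*\delta_a*\mu_N,\qquad
 \Omega=\{\exp(Y/\sqrt N)z:|Y|\le2,\ z\in Z\}.
\]
On $C(\Omega)$ consider the operator
\[
 \Pc F=\Psi_F\circ r,\qquad
 \Psi_F=e_N^\flat\bigl((\nu_N^\flat F)|_Z\bigr).
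\]
It is an idempotent of norm at most $C_0$. It fixes $\Phi\circ r$ for
every $\Phi\in e_N^\flat C(Z)$.

\begin{lemma}[The measure on the boundary]\label{lem:idempotent}
For $t$ and $N$ sufficiently large, every element of the support of $T$
maps $\Omega$ into itself, and
\[
 \|T^\flat-\Pc\|_{C(\Omega)\to C(\Omega)}\le C(\delta+e^{-ct}).
\]
The constants $C,c>0$ are independent of $\delta,t,N$.
\end{lemma}

\begin{lemma}[The measure in the representation]\label{lem:damping}
For $t\ge0$ one has
\[
 \limsup_{N\to\infty}\|\pi(T)\|
 \le C_\delta\,e^{-\theta t\,d_\alpha(H)}\|\pi(\exp tH)\|,
\]
with $C_\delta$ independent of $t$.
\end{lemma}

\begin{proof}[Deduction of Theorem~\ref{thm:harmonic}]
Choose first $\delta$ small, then $t$ large, and finally $N$ large.
By \eqref{eq:gap} we can arrange that $\|\pi(T)\|<1/4$ and that
$\|T^\flat-\Pc\|$ is as small as we wish in terms of $C_0$. The resolvent
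set of $T^\flat$ then contains the connected set
$\{|\zeta|\ge1/3,\ |\zeta-1|\ge1/3\}$, and the Riesz projection
\[
 \Pi=\frac1{2\pi i}\int_{|\zeta-1|=1/2}(\zeta-T^\flat)^{-1}\,d\zeta
\]
satisfies $\|\Pi-\Pc\|<1$.

Let $F\in\mathcal Y$, and let $\varphi$ be a smooth density supported in
the interior of $\Omega$. By \eqref{eq:equivariance} and continuity of
$\eta\mapsto F_\eta$,
\[
 \langle(T^\flat)^kF,\varphi\rangle=O(4^{-k}).
\]
Thus $\langle(\zeta-T^\flat)^{-1}F,\varphi\rangle$ extends
holomorphically to $|\zeta|>1/4$. It follows that $\Pi$ annihilates the
closure of $\mathcal Y|_\Omega$.

By Lemma~\ref{lem:frequency}(iii) there is $F\in\mathcal Y$ whose
restriction $\Phi=F|_Z$ is a nonzero element of $e_N^\flat C(Z)$. The
functions $F\circ a^k$ converge uniformly on $\Omega$ to $\Phi\circ r$.
Hence $\Pi(\Phi\circ r)=0$, whereas $\Pc(\Phi\circ r)=\Phi\circ r$.
This contradicts $\|\Pi-\Pc\|<1$.
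\end{proof}

\subsection{Proof of Lemma~\ref{lem:idempotent}}

For small $X\in\uf$ and $Y\in\bar\uf$ there is a smooth factorization
\[
 \exp X\exp Y\in\exp Y'\exp W\exp\uf
 \qquad(Y'\in\bar\uf,\ W\in\lf).
\]
Both $W$ and $Y'-Y$ vanish when $X=0$ or $Y=0$. They are therefore
$O(|X||Y|)$.

Let $x\in\Omega$ and $z=r(x)$. Apply to $x$ an element of the support of
$\mu_N$, then $a$, then an element of the support of $\psi_N$. For large
$N$ the resulting point has the form
\[
 \exp(Y''/\sqrt N)z'',\qquad
 |Y''|\le4e^{-ct},\qquad \operatorname{dist}(z'',z)\le C\delta/N.
\]
Here $c$ is the least eigenvalue of $\ad H$ on $\uf$. For large $t$ the
supports of $\nu_N$ and $e_N$ keep this point in $\Omega$.

Right translation by $\exp(Y''/\sqrt N)$ changes $\nu_N$ by $O(|Y''|)$
in total variation, uniformly in $N$. Moreover, $\nu_N$ commutes with
$K_S$. The integral of $F$ against the last two factors is consequently
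$\Psi_F(z'')+O(e^{-ct})\|F\|_\infty$. Lemma~\ref{lem:frequency}(ii) gives
\[
 |\Psi_F(z'')-\Psi_F(z)|\le C\delta\|F\|_\infty.
\]
Integration against the probability measures $\psi_N$ and $\mu_N$
completes the proof. \qed

\subsection{Proof of Lemma~\ref{lem:damping}}

Choose a Schwartz function $\phi$ on $\R$ such that
$\widehat\phi(y)=\int\phi(s)e^{isy}ds$ is supported in $[1/2,2]$ and
$\widehat\phi(1)=1$. Let $\phi_N$ be the image of $\phi(s)\,ds$ under
$s\mapsto\exp(sJ/N)$. Then $e_N*\phi_N=e_N$. Put $\mu^a=\Ad(a)_*\mu$.
We have
\begin{equation}\label{eq:factor}
 \pi(T)=\pi(e_N)\,\pi(\sigma_N)\,\pi(a),\qquad
 \sigma_N=\phi_N*\nu_N*\psi_N*\mu^a_N .
\end{equation}
We estimate the middle factor by passing to a nilpotent group.

\smallskip\noindent\emph{Step 1: transference.}
Let $D_N$ multiply $\bar\uf\oplus\uf$ by $N^{-1/2}$ and $\lf$ by
$N^{-1}$. The brackets $D_N^{-1}[D_N\cdot,D_N\cdot]$ converge to a
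two-step nilpotent bracket on $\gf$. In the limit, $\lf$ is central, and
$\uf$ and $\bar\uf$ are abelian. The bracket of $X\in\uf$ and
$Y\in\bar\uf$ is the $\lf$-component of $[X,Y]$. Let $\mathsf H$ be the
corresponding simply connected group. Under $j_N=\exp\circ D_N$ the
multiplication of $G$ converges to that of $\mathsf H$, with all
derivatives, on compact sets.

Put $\sigma=\phi*\nu*\psi*\mu^a$ on $\mathsf H$, with $\phi$ placed on
$\R J$. Define $R_\sigma h(x)=\int h(xy)\,d\sigma(y)$. We claim that
\begin{equation}\label{eq:transfer}
 \limsup_N\|\pi(\sigma_N)\|
 \le C\|R_\sigma\otimes1_E\|\le C'\|R_\sigma\|^\theta ,
\end{equation}
where the operators act on $L^2$ and the constants do not depend on $t$.
The second inequality is \eqref{eq:class}.

For the first we may truncate $\phi$, since $\phi_N$ is carried by $K$.
Choose compact sets $B,B'\subset\mathsf H$ with
$B\cdot\operatorname{supp}\sigma\subset B'$ and $0<|B'|\le2|B|$.
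For $u\in E$ put $h(x)=\pi(j_N(x))u$. On any fixed compact set the
operators $\pi(j_N(x))^{\pm1}$ are bounded, for large $N$, by a constant
depending only on $\pi$. The measure $\nu\otimes\psi\otimes\mu^a$ has a
smooth density on $\gf$. Convergence of the group laws therefore gives
convergence of the translated measures in total variation. Hence
\[
 \pi(j_N(x))\pi(\sigma_N)u
 =(R_\sigma\otimes1_E)(1_{B'}h)(x)+o(1)\|u\|
\]
uniformly in $x\in B$ and $u\in E$. Taking the $L^2$-average over $B$
proves \eqref{eq:transfer}.

\smallskip\noindent\emph{Step 2: the rank of the commutator form.}
Identify $\lf^*$ with $\lf$ by the Killing form. Decompose
$\uf=\bigoplus_\beta\uf_\beta$ into weight spaces for $\ker\alpha$, and
let $\bar\uf_\beta$ be the opposite spaces. Let $r_\beta$ be the rank of
$\ad X$ on $\uf_\beta$ for $0\ne X\in\gf^{\alpha'}$. Then
$d_\alpha=\frac12\sum_\beta r_\beta\beta$.

Suppose that $\xi\in\lf^*$ and $\xi(J)\ne0$, so that $\xi$ has a nonzero
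component in $\ssf$. Since $\ssf$ is simple, some $S$-conjugate of $\xi$
has a nonzero component in $\gf^{\alpha'}$. This is the highest root
space of $\lf$. Conjugating by $\exp(s\alpha^\vee)$ and rescaling, we
obtain a nonzero element of $\gf^{\alpha'}$ in the limit $s\to\infty$.
By semicontinuity, the pairing
\[
 \uf_\beta\times\bar\uf_\beta\to\R,\qquad(X,Y)\mapsto\xi([X,Y]),
\]
has rank at least $r_\beta$.

If $r_\beta>0$, its $r_\beta$-th singular value is thus a positive
continuous semialgebraic function on the closed slab
$\{1/2\le\xi(J)\le2\}$. By \L ojasiewicz's inequality it is at least
$c(1+|\xi|)^{-A}$ there, for some $c,A>0$.

\smallskip\noindent\emph{Step 3: the scalar norm.}
Take the Fourier transform along the central subgroup $\lf$. On the
fiber with character $e^{i\xi}$ the operator $R_\sigma$ becomes
\[
 \widehat\phi(\xi(J))\,\widehat\psi(\xi)\,
 \omega_\xi(\nu)\,\omega_\xi(\mu^a),
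\]
where $\omega_\xi$ is a unitary representation of $\mathsf H$. Only
$\xi$ in the slab contribute.

Diagonalize the pairings of Step~2 in orthonormal bases. For each
$\beta$ retain the $r_\beta$ largest singular values, and enumerate them
as $s_k$, with weights $\beta_k$. Let $\mathsf Q_k$ and $\mathsf P_k$ be
the corresponding self-adjoint generators in the directions $\uf$ and
$\bar\uf$. They satisfy the Weyl relations with constant $s_k$, and
different pairs commute. For such a pair, the Hilbert--Schmidt norm in
the Schr\"odinger model gives
\[
 \|f(\mathsf P_k)g(\mathsf Q_k)\|\le(2\pi s_k)^{-1/2}\|f\|_2\|g\|_2 .
\]
Since $\widehat\nu$ and $\widehat\mu$ are Schwartz functions, it follows
that
\begin{align*}
 \|\omega_\xi(\nu)\omega_\xi(\mu^a)\|
 &\le C_\delta\prod_k\bigl\|(1+\mathsf P_k^2)^{-1/2}
       (1+e^{2t\beta_k(H)}\mathsf Q_k^2)^{-1/2}\bigr\|\\
 &\le C_\delta\prod_k\bigl(s_ke^{t\beta_k(H)}\bigr)^{-1/2}
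 \le C_\delta(1+|\xi|)^{A'}e^{-t\,d_\alpha(H)}.
\end{align*}
The rapid decay of $\widehat\psi$ absorbs the polynomial factor. Thus
$\|R_\sigma\|\le C_\delta e^{-t\,d_\alpha(H)}$. Together with
\eqref{eq:factor} and \eqref{eq:transfer} this proves the lemma. \qed

\section{Actions without fixed points}\label{sec:examples}

\subsection{From Hilbert spaces to $\Ec_\theta$}

\begin{lemma}\label{lem:failure}
Let $\Hc\subset\mathcal D'(\Fc)$ be a continuously embedded Hilbert
space on which $G$ acts continuously, with
$\|F\circ g\|\le Cw_0(g)\|F\|$. Suppose that $\Hc$ contains a nonconstant
element. If $w\ge c\,w_0^\theta$ for some $c>0$, then both
$\mathrm T(w,\theta)$ and $\mathrm F(w,\theta)$ fail.
\end{lemma}

\begin{proof}
By smoothing, $\Hc$ contains a nonconstant smooth function $F$. Its
Poisson transform $u$ is nonconstant. The average $\int_KF\circ gk\,dk$
is the constant function $u(g)$, so $1\in\Hc$.

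Put $\Hc_\theta=(C(\Fc),\Hc)_\theta$ for $\theta<1$, and $\Hc_1=\Hc$.
This space is reflexive, belongs to $\Ec_\theta$, and contains $1$ and
$F$. Since $G$ acts isometrically on $C(\Fc)$, the transposed
representation on $E=\Hc_\theta^*$ has growth $w_0^\theta$.

The affine hyperplane $\{\ell\in E:\ell(1)=1\}$ is invariant. A fixed
point $\ell$ would satisfy $\ell(F)=u(g)$ for all $g$, which is
impossible. This disproves $\mathrm F(w,\theta)$. The functions $f_j$ in
$\mathrm T(w,\theta)$ satisfy $\int f_j\to1$, so their limit would
preserve the hyperplane and produce a fixed point in it.
\end{proof}

By \eqref{eq:equivariance}, the lemma applies whenever a Hilbert
representation of growth $w_0$ has a harmonic vector that is not
invariant. One takes for $\Hc$ the space of all $F_\eta$, with the
quotient norm.

\subsection{Unitary and orthogonal groups}

Write $e^{\pm r_1},\dots,e^{\pm r_m}$, with $r_1\ge\dots\ge r_m\ge0$, for
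the singular values of $g\in\SU(m,n)$, omitting $n-m$ values equal to
one.

\begin{prop}\label{prop:ladder}
Let $G=\SU(m,n)$ with $2\le m\le n$, or $G=\SO_0(m,n)$ with
$2\le m\le n-3$. There is a Hilbert representation of growth
$w_0(g)=e^{r_1+\dots+r_{m-1}}$ with a harmonic vector that is not
invariant.
\end{prop}

\begin{proof}
The element
$g=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)\in\SU(m,n)$
acts on the open unit ball $\mathbb D$ of complex $m\times n$ matrices
by $gz=(Az+B)(Cz+D)^{-1}$. Put $j_1=A-(gz)C$ and $j_2=Cz+D$. Then
\[
 d(gz)=j_1\,dz\,j_2^{-1},\qquad \det j_1\det j_2=1.
\]

\smallskip\noindent\emph{A unitary factor.}
The matrix kernel
\[
 \mathcal K(z,\zeta)=\det(1-\zeta^*z)^{-1}(1-\zeta^*z)^{-1}
 =\pi^{-n}\int_{\C^n}yy^*e^{(\zeta y)^*zy}e^{-|y|^2}\,dy
\]
is positive definite by the integral formula. It defines a Hilbert space
$\Hc_0$ of holomorphic $\C^n$-valued functions containing the constants.
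The transformation rule for $1-\zeta^*z$ shows that
\[
 f\longmapsto(\det j_2)^{-1}j_2^{-1}(f\circ g)
\]
is unitary on $\Hc_0$. This is one of the classical ladder
representations.

\smallskip\noindent\emph{A finite-dimensional factor.}
Let $R(z)=(1,-z)$, a matrix of size $m\times(m+n)$. It satisfies
$R(gz)g=j_1R(z)$. For
$v=v_1\wedge\dots\wedge v_{m-1}\in\bigwedge^{m-1}\C^{m+n}$ define a row
vector $h_v(z)$ by
\[
 h_v(z)x=\det\bigl(R(z)v_1,\dots,R(z)v_{m-1},x\bigr)\qquad(x\in\C^m).
\]
Then $h_v(gz)j_1=(\det j_1)\,h_{g^{-1}v}(z)$. Hence the map
\[
 v\otimes f\longmapsto h_v(z)\,dz\,f(z)
\]
from $\bigwedge^{m-1}\C^{m+n}\otimes\Hc_0$ to holomorphic one-forms is
equivariant. Give its image $\Hc'$ the quotient norm. Pullback by $g$ has
norm at most $\|\bigwedge^{m-1}g^{-1}\|=w_0(g)$ on $\Hc'$. All the forms
$dz_{kl}$ belong to $\Hc'$.

\smallskip\noindent\emph{Primitives.}
Let $V$ be the Hilbert space of holomorphic functions $F$ with
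$dF\in\Hc'$, with norm given by $|F(0)|^2+\|dF\|^2$. Divide the geodesic
from $0$ to $g0$ into steps of length at most one. Since $m\ge2$, the
resulting bounds form a geometric series, and
\[
 |F(g0)-F(0)|\le Cw_0(g)\|dF\|.
\]
Thus $V^*$ carries a representation of growth $w_0$. Polynomials in $V$
are dense, by Fej\'er summation for the rotations $z\mapsto e^{is}z$.

For $G=\SU(m,n)$, evaluation at $0$ is harmonic by the mean value
property. It is not invariant, since $z_{11}\in V$.

\smallskip\noindent\emph{The real boundary.}
For $G=\SO_0(m,n)$ let $\Sigma$ be the manifold of real matrices with
$zz^t=1$. Both $G$ and $K$ act transitively on it. We claim that
\[
 \ell(F)=\lim_{\tau\uparrow1}\int_\Sigma F(\tau z)\,dz
\]
defines a bounded functional on $V$. The limit exists on polynomials, so
we need only a bound uniform in $\tau$.

Write $F(\tau z)-F(0)$ as a radial integral of $dF$. By the reproducing
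property in $\Hc_0$, it suffices to show that
\begin{equation}\label{eq:trace}
 \int_0^1\!\!\int_0^1\!\int_\Sigma\!\int_\Sigma
 \|\mathcal K(tz,s\zeta)\|\,dz\,d\zeta\,ds\,dt<\infty .
\end{equation}
The integrand is at most $2^m(1-st)^{-1}\det(1-z\zeta^t)^{-1}$, and
$(1-st)^{-1}$ is integrable. The matrix $z\zeta^t$ is distributed as the
upper $m\times m$ corner $[k]_m$ of a Haar element $k\in\mathrm O(n)$.

We use the factorization of Neretin \cite{N}. Separating the first row
and column, put
\[
 k'=k_{22}+k_{21}(1-k_{11})^{-1}k_{12}\in\mathrm O(n-1).
\]
By equivariance, $k'$ is Haar distributed and independent of $k_{11}$.
The Schur complement formula gives
$\det(1-[k]_m)=(1-k_{11})\det(1-[k']_{m-1})$. Thus $\det(1-[k]_m)$ is a
product of independent factors $1-x_l$, where $x_l$ is a coordinate of a
uniform point of $S^l$ and $n-m\le l\le n-1$. The function $(1-x_l)^{-1}$
is integrable for $l\ge3$. This proves \eqref{eq:trace}.

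The $K$-invariant probability measure on $\Sigma$ is unique, so $\ell$ is
harmonic. Finally $\ell(z_{11})=0$, while $\ell(z_{11}\circ g)\to1$ along
a sequence contracting almost all of $\Sigma$ to the point $(1,0)$.
Hence $\ell$ is not invariant.
\end{proof}

\subsection{Complex groups}

Let $G$ be complex of type $D_n$, $n\ge4$, or of type $E_6,E_7,E_8$. Let
$\varpi$ be the fundamental weight of the branch node, and let $\rho_0$
be the sum of all fundamental weights. Thus $\rho=2\rho_0$. The Joseph
ideal has infinitesimal character $\rho_0-\varpi$ \cite{J}, and the
associated minimal representation is unitary \cite{T}. In our
normalization this says that the irreducible spherical representation
$(\pi_0,E_0)$ with parameter $\lambda=\rho-2\varpi$ is unitary.

\begin{prop}\label{prop:complex}
Lemma~\ref{lem:failure} applies with $w_0(g)=e^{2\varpi(\kappa(g))}$.
\end{prop}

\begin{proof}
The parameter $\lambda$ is dominant. The boundary values of the
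coefficients of the spherical vector therefore embed $E_0^*$ in the
distributions satisfying $F(gman)=a^{-2\varpi}F(g)$.

Let $V=V_\varpi\otimes\overline{V_\varpi}$, where $V_\varpi$ is the
fundamental representation. Its highest weight vector $v$ is fixed by
$MN$ and has weight $2\varpi$. Multiplication by the functions
$g\mapsto\langle gv,\eta\rangle$, $\eta\in V^*$, gives a continuous
equivariant map $E_0^*\otimes V^*\to\mathcal D'(\Fc)$. The image has
dimension at least $\dim V>1$. With the quotient norm its growth is at
most $\|g\|_V=w_0(g)$.
\end{proof}

\subsection{Hermitian groups}

Let $G$ be Hermitian of real rank $m\ge2$. Write $a$ for the multiplicity
of the roots $e_k\pm e_l$, and $2b$ for that of the roots $e_k$.

\begin{prop}\label{prop:hermitian}
If $a$ is even, then Lemma~\ref{lem:failure} applies with
$w_0=\Lambda^{a/2}$.
\end{prop}

\begin{proof}
Let $h(z,\zeta)$ be the generic norm of the bounded domain $G/K$. The
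kernel $h^{-a/2}$ is positive definite and defines a unitary multiplier
representation of a cover of $G$. The functions $h(\cdot,\zeta)^{a/2}$
span a finite-dimensional representation with the inverse multiplier and
highest restricted weight $\frac a2\sum e_k$; see \cite{FK}.

Multiplication maps the tensor product onto a Hilbert space of
holomorphic functions. On this space $G$ acts by composition, with growth
$\Lambda^{a/2}$. The space contains nonconstant functions. Evaluation at
the origin is therefore a harmonic vector of its dual that is not
invariant.
\end{proof}

\section{The critical rates}\label{sec:rates}

Let $\gf_c$ be the $c$-eigenspace of $\ad H$. For dominant $H$ with
$\alpha(H)=0$, formula \eqref{eq:d} reads
\begin{equation}\label{eq:ranks}
 d_\alpha(H)=\tfrac12\sum_{c>0}c\cdot
 \operatorname{rank}_\R(\ad X|\gf_c).
\end{equation}

\subsection{Proof of Theorem~\ref{thm:A}}

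Use the standard coordinates $e_1,\dots,e_m$ on $\af$. The Weyl group
consists of all signed permutations. Let $H_j$ have its first $j$
coordinates equal to one and the others zero.

Suppose that $\gamma_w(H_{m-1})\ge\theta(m-1)$. Average a dominant vector
$(r_1,\dots,r_m)$ over permutations of the first $m-1$ coordinates and
the sign of the last. Convexity gives
\[
 \gamma_w(r_1,\dots,r_m)\ge\theta(r_1+\dots+r_{m-1}).
\]
By \eqref{eq:fekete}, Proposition~\ref{prop:ladder} and
Lemma~\ref{lem:failure}, both properties fail.

Suppose now that $\gamma_w(H_{m-1})<\theta(m-1)$. For the last simple
root $\alpha$ and each $k<m$, the operator $\ad X$ has rank two on
$\gf^{e_k-e_m}+\gf^{e_k}+\gf^{e_k+e_m}$. In the unitary case its image is
$\gf^{e_k+e_m}$. In the orthogonal case its image consists of one line in
$\gf^{e_k}$ and the line $\gf^{e_k+e_m}$. It vanishes on the remaining
root spaces in $\uf$. Thus $d_\alpha(H_{m-1})=m-1$.

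For $\alpha=e_i-e_{i+1}$ we use $H_m$. Averaging the permutations of
$H_{m-1}$ gives
\[
 \gamma_w(H_m)\le\frac m{m-1}\gamma_w(H_{m-1})<\theta m .
\]
For $\SU(m,n)$ we have $\gf_1=\C^m\otimes\C^{n-m}$, and $\gf_2$ is the
space of skew-Hermitian $m\times m$ matrices. The ranks of $\ad X$ are
$2(n-m)$ and $2m-2$, so $d_\alpha(H_m)=m+n-2\ge m$. For $\SO_0(m,n)$ we
have $\gf_1=\R^m\otimes\R^{n-m}$ and $\gf_2=\bigwedge^2\R^m$. The ranks
are $n-m$ and $m-2$, so $d_\alpha(H_m)=(m+n-4)/2\ge m$.
Theorem~\ref{thm:B} now applies. \qed

\subsection{Proof of Theorem~\ref{thm:C} for complex groups}

We use Bourbaki's numbering and write $\tilde\alpha$ for the highest
root, so that $\|\Ad g\|=e^{\tilde\alpha(\kappa(g))}$. Let $H$ be the
fundamental coweight of an end node $j$. All simple roots
$\alpha\ne\alpha_j$ are conjugate under the Weyl group of its Levi
subgroup. Formula \eqref{eq:ranks} gives the following values, where the
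dimensions and ranks are complex.
\[
\begin{array}{c|c|c|c|c|c|c}
 G&j&\text{Levi}&\dim\gf_1,\dim\gf_2,\dots&\text{ranks}
   &d_\alpha(H)&\tilde\alpha(H)\\ \hline
 D_n&n-1,\ n&A_{n-1}&\binom n2&n-2&n-2&1\\
 E_6&1,\ 6&D_5&16&4&4&1\\
 E_7&7&E_6&27&6&6&1\\
 E_7&2&A_6&35,\ 7&10,\ 1&12&2\\
 E_8&1&D_7&64,\ 14&16,\ 2&20&2\\
 E_8&2&A_7&56,\ 28,\ 8&15,\ 6,\ 1&30&3
\end{array}
\]
In every row $d_\alpha(H)=s_G\tilde\alpha(H)$. Each group occurs with two
different nodes, so every simple root is covered. Theorem~\ref{thm:B}
gives both properties for $s<\theta s_G$.

For the converse, Proposition~\ref{prop:complex} reduces us to checking
that $2\varpi\le s_G\tilde\alpha$ on $\overline{\af^+}$. In type $D_n$
this is the inequality $2(e_1+\dots+e_{n-2})\le(n-2)(e_1+e_2)$. In type
$E$ it holds coefficient by coefficient in the basis of simple roots:
\[
\begin{array}{c|l|l}
 &\varpi&\tilde\alpha\\ \hline
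 E_6&(2,3,4,6,4,2)&(1,2,2,3,2,1)\\
 E_7&(4,6,8,12,9,6,3)&(2,2,3,4,3,2,1)\\
 E_8&(10,15,20,30,24,18,12,6)&(2,3,4,6,5,4,3,2)
\end{array}
\]
This completes the proof for the complex groups. \qed

\subsection{Proof of Theorem~\ref{thm:C} for Hermitian groups}

For $\SO^*(2n)$ we have $m=\lfloor n/2\rfloor$ and $a=4$, with $b=0$ for
even $n$ and $b=2$ for odd $n$. For the two exceptional groups $(m,a,b)$
is $(2,6,4)$ and $(3,8,0)$. In each case $s_G=a/2$, so
Proposition~\ref{prop:hermitian} gives failure for $s\ge\theta s_G$.

Define $H_1$ and $H_2$ as in the proof of Theorem~\ref{thm:A}. Then
$\gamma_\Lambda(H_j)=j$. For the last simple root, $d_\alpha(H_1)=a/2$.
For $\alpha=e_i-e_{i+1}$ with $i\ge2$, we have $d_\alpha(H_1)=a$.

It remains to treat $\alpha=e_1-e_2$, for which we use $H_2$. The
operator $\ad X$ maps the root spaces of $e_2\pm e_k$, $k\ge3$, and of
$e_2$ isomorphically onto those of $e_1\pm e_k$ and $e_1$. It has rank
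two on $\gf^{2e_2}+\gf^{e_1+e_2}+\gf^{2e_1}$. Hence
\[
 d_\alpha(H_2)=a(m-2)+b+2\ge a
\]
for all the listed groups. Theorem~\ref{thm:B} gives both properties for
$s<\theta a/2$. \qed

\begin{thebibliography}{BGKKS}

\bibitem[BS]{BS} E.~P. van den Ban and H. Schlichtkrull,
\emph{Asymptotic expansions and boundary values of eigenfunctions on
Riemannian symmetric spaces}, J. Reine Angew. Math. \textbf{380} (1987).

\bibitem[BGKKS]{BGKKS} J. Bernstein, P. Ganguly, B. Kr\"otz, J.~J. Kuit
and E. Sayag, \emph{Sobolev gap of Harish-Chandra modules}, arXiv
preprint (2025).

\bibitem[BFH]{BFH} A. Brown, D. Fisher and S. Hurtado,
\emph{Zimmer's conjecture: subexponential growth, measure rigidity, and
strong property (T)}, Ann. of Math. \textbf{196} (2022).

\bibitem[CW]{CW} R.~R. Coifman and G. Weiss, \emph{Transference methods
in analysis}, CBMS Regional Conference Series \textbf{31}, 1977.

\bibitem[FK]{FK} J. Faraut and A. Kor\'anyi, \emph{Function spaces and
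reproducing kernels on bounded symmetric domains}, J. Funct. Anal.
\textbf{88} (1990).

\bibitem[J]{J} A. Joseph, \emph{The minimal orbit in a simple Lie algebra
and its associated maximal ideal}, Ann. Sci. \'Ecole Norm. Sup.
\textbf{9} (1976).

\bibitem[LMS]{LMS} T. de Laat, M. Mimura and M. de la Salle, \emph{On
strong property (T) and fixed point properties for Lie groups}, Ann.
Inst. Fourier \textbf{66} (2016).

\bibitem[LS]{LS} T. de Laat and M. de la Salle, \emph{Strong property (T)
for higher-rank simple Lie groups}, Proc. Lond. Math. Soc. \textbf{111}
(2015).

\bibitem[L]{L} V. Lafforgue, \emph{Un renforcement de la propri\'et\'e
(T)}, Duke Math. J. \textbf{143} (2008).

\bibitem[N]{N} Yu.~A. Neretin, \emph{Hua-type integrals over unitary
groups and over projective limits of unitary groups}, Duke Math. J.
\textbf{114} (2002).

\bibitem[Oh]{Oh} H. Oh, \emph{Uniform pointwise bounds for matrix
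coefficients of unitary representations and applications to Kazhdan
constants}, Duke Math. J. \textbf{113} (2002).

\bibitem[Op]{Op} I. Oppenheim, \emph{Banach property (T) for
$\SL_n(\mathbb Z)$ and its applications}, Invent. Math. \textbf{234}
(2023).

\bibitem[P]{P} G. Pisier, \emph{Complex interpolation between Hilbert,
Banach and operator spaces}, Mem. Amer. Math. Soc. \textbf{207} (2010).

\bibitem[S1]{S1} M. de la Salle, \emph{Strong property (T) for
higher-rank lattices}, Acta Math. \textbf{223} (2019).

\bibitem[S2]{S2} M. de la Salle, \emph{A local characterization of
Kazhdan projections and applications}, Comment. Math. Helv. \textbf{94}
(2019).

\bibitem[Sh]{Sh} Y. Shalom, \emph{Rigidity of commensurators and
irreducible lattices}, Invent. Math. \textbf{141} (2000).

\bibitem[T]{T} P. Torasso, \emph{M\'ethode des orbites de
Kirillov--Duflo et repr\'esentations minimales des groupes simples sur un
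corps local de caract\'eristique nulle}, Duke Math. J. \textbf{90} (1997).

\end{thebibliography}

\end{document}
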